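\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}

\begin{document}
\title[Pisier's dichotomy problem]{Subspaces of $\ell^\infty_N$ of superlogarithmic dimension and Pisier's dichotomy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $n$-dimensional subspace of $\ell^\infty_N$ contains a copy of $\ell^\infty_m$, with distortion bounded by a numerical constant, where $m\ge c\sqrt{n/\ln(eN/n)}$. This solves Pisier's dichotomy problem: $n$-dimensional subspaces of a Banach space of finite cotype embed in $\ell^\infty_N$ with bounded distortion only if $N$ is exponential in $n$.
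\end{abstract}


\maketitle

\section{Main Results}
All Banach spaces below are real, $d_{BM}$ is the Banach-Mazur distance, and $\ell^\infty_N$ is $\mathbb R^N$ with the maximum norm. A space $Y$ is a {\em $\lambda$-copy} of $Y'$ if $d_{BM}(Y,Y')\le\lambda$. For $2\le q<\infty$ the {\em cotype $q$ constant} $C_q(X)\in[1,\infty]$ of a space $X\ne\{0\}$ is the least number such that
\[
\Bigl(\sum_l\|x_l\|^q\Bigr)^{\frac1q}\le C_q(X)\cdot\E\,\Bigl\|\sum_l\varepsilon_lx_l\Bigr\|
\]
for all finite sequences $\{x_l\}\subset X$. Here the $\varepsilon_l$ are independent symmetric random signs.

Every $n$-dimensional space has a $2$-copy in $\ell^\infty_N$ with $N=5^n$, so subspaces of $\ell^\infty_N$ of logarithmic dimension have no special structure. {\em Pisier's dichotomy problem} (see \cite{P1} and the introduction to \cite{ST}) asks whether $n$-dimensional subspaces of $\ell^\infty_N$ must contain uniformly isomorphic copies of $\ell^\infty_m$ with $m\to\infty$ as soon as $n/\ln N\to\infty$. We show that they must. For $1\le n\le N$ put
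\[
M=M(n,N):=\frac{n}{\ln(eN/n)}.
\]

\begin{Th}\label{te1}
There are numerical constants $c,C>0$ such that every $n$-dimensional subspace of $\ell^\infty_N$ contains a $C$-copy of $\ell^\infty_m$ with
\[
m\ge c\sqrt M.
\]
\end{Th}

The same method estimates the cotype constants.

\begin{Th}\label{te2}
There is a numerical constant $c'>0$ such that every $n$-dimensional subspace $X\subset\ell^\infty_N$ satisfies
\begin{equation}\label{cot}
C_q(X)\ge c'\cdot\frac{M^{\frac1q}}{\ln(M+2)},\qquad 2\le q<\infty.
\end{equation}
\end{Th}

Neither of the exponents $\frac12$ and $\frac1q$ can be increased, see Remark \ref{sharp}. The dichotomy itself reads as follows.

\begin{Cor}\label{c1}
For each infinite-dimensional Banach space $Z$ exactly one of the following holds.
\begin{itemize}
\item[(i)] $Z$ contains a $\lambda$-copy of $\ell^\infty_m$ for all $m\in\N$ and $\lambda>1$.
\item[(ii)] For each $\lambda\ge1$ there is $\gamma>0$ such that $N\ge e^{\gamma n}$ whenever a subspace of $Z$ of dimension $n\ge2$ has a $\lambda$-copy in $\ell^\infty_N$.
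\end{itemize}
\end{Cor}

Copies of $\ell^\infty_m$ with $m$ of order $\sqrt n$ were found by Figiel and Johnson \cite{FJ} for $n$ proportional to $N$, and by Bourgain \cite{B} for $n\ge N^\delta$, with constants depending on $\delta$. Schechtman and Tomczak-Jaegermann \cite{ST} obtained $m$ of order $\sqrt n/(\ln N\cdot\ln\ln N)$, which is nontrivial for $n\gg(\ln N\cdot\ln\ln N)^2$. (The copies in \cite{B} and \cite{ST} are almost isometric; Theorem \ref{te1} does not assert this.) Alternative (ii) was known for spaces of nontrivial type, by an argument of Maurey \cite{P1}, and for spaces of cotype $2$, as a consequence of the volume ratio theorem of \cite{BM2}. For translation invariant spaces see \cite{BM1}. In general, Maurey's argument combined with Pisier's logarithmic bound for the Rademacher projection \cite[Ch.~2]{P2} gives \eqref{cot} with $\ln(n+1)$ in the denominator. This says nothing when $M\to\infty$ slowly, and, as far as we know, that case has remained open.

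Two steps of our proof resemble Brudnyi's use of the method of Landau in \cite{Br}: an estimate that loses a large counting factor is applied to a high power, and the loss disappears when the root is taken. First, we compare $n$-dimensional volumes, so that only $n$-th roots of covering numbers matter. Second, in place of $m$ vectors we construct $m^{2^j}$ vectors, for some $j$ that we cannot control, with a loss of order $8^j$. Then we take the root of order $2^j$.

The embeddings constructed in \cite{Br} also carry Theorem \ref{te1} over to function algebras. Let $K$ be a compact Hausdorff space, and let $F_0\subseteq F_1\subseteq\cdots$ be subspaces of $C(K)$ such that $F_i\cdot F_j\subset F_{i+j}$ and $n_d:=\dim F_d<\infty$.

\begin{Cor}\label{c2}
For all $d,p\in\N$, every $n$-dimensional subspace of $F_d$ contains a $\lambda$-copy of $\ell^\infty_m$ with
\[
\lambda=C\cdot(n_{dp})^{\frac1p}\qquad\text{and}\qquad m\ge c\cdot\sqrt{\frac{n}{\ln(e\,n_{dp})}}.
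\]
\end{Cor}

\section{Basic Examples: Spaces of Polynomials and of Operators}
For a compact set $K\subset\mathbb R^k$ and $d\ge1$, write $\mathcal P^k_d|_K$ for the subspace of $C(K)$ formed by polynomials of degree at most $d$. No regularity of $K$ is needed for the following property.\medskip

\noindent (A) {\em Every $n$-dimensional subspace of $\mathcal P^k_d|_K$ contains a $2eC$-copy of $\ell^\infty_m$ with}
\[
m\ge c\cdot\sqrt{\frac{n}{5k\ln(d+1)}}.
\]

To see this, take $p:=kd$ in Corollary \ref{c2}. Then $n_{dp}\le\binom{kd^2+k}{k}\le\bigl(e(1+d^2)\bigr)^k$, and therefore
\begin{equation}\label{pol}
(n_{dp})^{\frac1p}\le\bigl(e(1+d^2)\bigr)^{\frac1d}\le2e,\qquad \ln(e\,n_{dp})\le5k\ln(d+1).
\end{equation}

A $\lambda$-copy of $\ell^\infty_m$ has cotype $q$ constant at least $m^{1/q}/\lambda$. Hence (A) yields:\medskip

\noindent (B) {\em For all $q\ge 2$ and $A\ge 1$ there is a constant $c(q,A)$ such that every subspace $X\subset\mathcal P^k_d|_K$ with $C_q(X)\le A$ satisfies}
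\[
\dim X\le c(q,A)\cdot k\ln(d+1).
\]

The order is correct in both $k$ and $d$. Take $K=[-1,1]^k$ and the Chebyshev polynomials $T_{3^j}(t_i)$ with $1\le i\le k$ and $1\le 3^j\le d$. After the substitution $t_i=\cos u_i$, integration against the Riesz product $\prod_{i,j}(1+\operatorname{sign}(a_{ij})\cos3^ju_i)$ gives $\|\sum a_{ij}T_{3^j}(t_i)\|_K\ge\frac12\sum|a_{ij}|$. So these polynomials span a $2$-copy of $\ell^1_n$ with $n\ge k\log_3(d+1)$, and its cotype $2$ constant is bounded by a numerical constant.\medskip

\noindent (C) {\em Let $E_1,E_2$ be $k$-dimensional Banach spaces. Every $n$-dimensional space of operators $E_1\to E_2$, with the operator norm, contains a $4C$-copy of $\ell^\infty_m$ with $m\ge c\sqrt{n/(5k)}$.}\medskip

In fact, $\frac12$-nets in the unit spheres of $E_1$ and $E_2^*$ provide a $4$-copy of the space of all such operators in $\ell^\infty_N$ with $N=25^k$, and Theorem \ref{te1} applies. The threshold $n\gg k$ is again sharp: operators on $\ell^2_k$ whose matrices vanish outside the first column form a $k$-dimensional Hilbert space.

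\begin{Rem}\label{sharp}
{\rm (1) As is known from \cite{FJ}, the exponent $\frac12$ in Theorem \ref{te1} is optimal. Here is a short argument. By Kashin's theorem (see \cite[Ch.~6]{P2}) there is an $n$-dimensional $X\subset\ell^\infty_{2n}$ on which $\|x\|_1\ge\kappa\sqrt n\,\|x\|_2$, with a numerical constant $\kappa>0$. A $\lambda$-copy of $\ell^\infty_m$ in $X$ has a basis $y_1,\dots,y_m$ with $\|y_l\|_\infty\ge1$ and $\sum_l|y_l(i)|\le\lambda$ for all coordinates $i$. Summing over $i$ we get $m\le2\lambda\sqrt n/\kappa$.

(2) The $\ell^\infty$-sum of $u$ copies of $\ell^2_k$ has dimension $n=uk$ and has a $2$-copy in $\ell^\infty_N$ with $N=u\cdot5^k$. Here $u/3\le M\le u$ for every $k$. Comparison with the $\ell^q$-sum bounds its cotype $q$ constant by $c(q)\cdot u^{1/q}$. Thus for each $q$ estimate \eqref{cot} is sharp up to the factor $\ln(M+2)$.

(3) We do not know whether this factor can be removed. Nor do we know the best order of $m$ in Theorem \ref{te1} when $n$ is very large compared with $M$. By (2) with $q=2$, it lies between $\sqrt M$ and $M$.}
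\end{Rem}

\section{Proofs}
Let $\mathcal N(A,B)$ be the least number of translates of $B$ that cover $A$. We need Pisier's regular version of Milman's ellipsoid theorem \cite[Cor.~7.16]{P2}: {\em there is a numerical constant $a>0$ such that for every origin-symmetric convex body $W$ in an $n$-dimensional space there is an origin-symmetric ellipsoid $\mathcal E$ with}
\begin{equation}\label{reg}
\max\{\mathcal N(W,t\mathcal E),\,\mathcal N(\mathcal E,tW)\}\le e^{an/t}\quad\text{\em for all}\quad t\ge1.
\end{equation}

By {\em selectors of mean $\rho$} we mean independent $\{0,1\}$-valued random variables $\delta_l$ with $\E\delta_l=\rho$, independent also of the signs $\varepsilon_l$. The first lemma inserts selectors into the known proof, by Bernstein's inequality, of the logarithmic bound for the Rademacher projection (cf.\ \cite{BM2}, \cite{M}).

\begin{Lm}\label{le1}
Let $|\cdot|$ be a Euclidean norm and $p$ a seminorm on a finite-dimensional space $X$, with $p\le D|\cdot|$. Let $\Phi:\{-1,1\}^R\to X$ satisfy $|\Phi|\le1$ and $p(\Phi)\le b$ everywhere, and put $x_l:=\E\,\varepsilon_l\Phi(\varepsilon)$. Then for selectors of mean $\rho\in(0,\frac14]$ and every $s\in\N$,
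\[
\E\,p\Bigl(\sum_{l=1}^R\delta_l\varepsilon_lx_l\Bigr)\le s\cdot\bigl(b+D\rho^{\frac s2}\bigr).
\]
\end{Lm}

\begin{proof}
Extend $\Phi$ to $[-1,1]^R$ by its Walsh expansion $\Phi(t)=\sum_A\hat\Phi(A)\prod_{l\in A}t_l$. The values of the extension are convex combinations of the values at the vertices, so $p(\Phi)\le b$ on $[-1,1]^R$. Let $\Phi_d$ be the homogeneous part of $\Phi$ of degree $d$, and let $\xi:=(\delta_l\varepsilon_l)_{l\le R}$. Then $\Phi_1(\xi)=\sum_l\delta_l\varepsilon_lx_l$, and by orthogonality
\begin{equation}\label{par}
\E|\Phi_d(\xi)|^2=\rho^d\sum_{\card A=d}|\hat\Phi(A)|^2\le\rho^d.
\end{equation}
For fixed $\xi$ consider the polynomial $P(z):=\sum_{d\le s}z^d\Phi_d(\xi)=\Phi(z\xi)-\sum_{d>s}z^d\Phi_d(\xi)$. Bernstein's inequality says that $|Q'(0)|\le s\max_{[-1,1]}|Q|$ for real polynomials $Q$ of degree at most $s$. Applying it to $Q=f\circ P$ for all linear functionals $f$ with $|f|\le p$, we obtain
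\[
p(\Phi_1(\xi))\le s\cdot\max_{z\in[-1,1]}p(P(z))\le s\cdot\Bigl(b+D\sum_{d>s}|\Phi_d(\xi)|\Bigr).
\]
Now take expectations and use \eqref{par} together with $\sum_{d>s}\rho^{d/2}\le\rho^{s/2}$.
\end{proof}

The next lemma is the main step in the proofs of both theorems. Put $\theta:=\frac1{16}e^{-2a-3}$.

\begin{Lm}\label{le2}
Let $X\subset\ell^\infty_N$ be $n$-dimensional and let $r$ be an integer with $2\le r\le M$. Then there are an integer $j\ge0$ and vectors $x_1,\dots,x_R$ in the unit ball of $X$, where $R:=r^{2^j}$, such that
\begin{equation}\label{ab}
\sum_{l=1}^R\|x_l\|\ge\theta\,8^{-j}R,\qquad\quad\sum_{l=1}^Rf(x_l)^2\le\|f\|^2\quad\text{for all}\quad f\in X^*,
\end{equation}
and, for selectors of any mean $\rho\in(0,\frac14]$,
\begin{equation}\label{cc}
\E\,\Bigl\|\sum_{l=1}^R\delta_l\varepsilon_lx_l\Bigr\|\le6L,\qquad\text{where}\quad L:=\left\lceil\frac{8\ln(2R)}{\ln(1/\rho)}\right\rceil.
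\end{equation}
\end{Lm}

\begin{proof}
{\em Step 1: auxiliary norms on $X^*$.} Let $W$ be the closed unit ball of $X^*$ and let $\mathcal E\subset X^*$ satisfy \eqref{reg}. Then $|x|:=\max_{f\in\mathcal E}f(x)$ is a Euclidean norm on $X$. Put $r_j:=r^{2^j}$, and let $J\ge1$ be the least integer with $\exp(an/r_J^2)<2$.

We define finite symmetric sets $\Gamma_0,\dots,\Gamma_J\subset W$. The set $\Gamma_0$ consists of the restrictions to $X$ of the coordinate functionals and their negatives. Thus $W=\conv\Gamma_0$ and $\card\Gamma_0\le2N$. For $1\le j<J$, cover $W$ by at most $\exp(an/r_j^2)$ translates of $r_j^2\mathcal E$, each meeting $W$, and pick a point of $W$ in each of them. Let $\Gamma_j$ consist of these points and their negatives. By the minimality of $J$,
\begin{equation}\label{card}
\card\Gamma_j\le2\exp(an/r_j^2)\le\exp(2an/r_j^2),\qquad1\le j<J.
\end{equation}
Finally, $W$ lies in a single translate of $r_J^2\mathcal E$ and hence, by symmetry, in $r_J^2\mathcal E$ itself. We put $\Gamma_J:=\{0\}$. Thus
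\begin{equation}\label{net}
W\subset\Gamma_j+2r_j^2\mathcal E,\qquad1\le j\le J.
\end{equation}
Consider the symmetric convex bodies
\[
U_J:=W+\mathcal E,\qquad U_j:=U_{j+1}+4^j\conv\Gamma_j,\quad1\le j<J,
\]
and let $\|\cdot\|_{U_j}$ be the norm on $X^*$ with unit ball $U_j$.\smallskip

{\em Step 2: choice of $j$.} We claim that there are $j\in\{0,\dots,J-1\}$ and $f_1,\dots,f_{r_j}\in\Gamma_j$, not necessarily distinct, such that
\begin{equation}\label{big}
\E\,\Bigl\|\sum_{l=1}^{r_j}\varepsilon_lf_l\Bigr\|_{U_{j+1}}>\theta\,8^{-j}r_j.
\end{equation}

Assume the contrary. We apply Maurey's empirical method \cite{P1}. Given $f\in\conv\Gamma_j$, take independent $\Gamma_j$-valued random vectors $\varphi_1,\dots,\varphi_{r_j}$ with mean $f$. By symmetrization,
\[
\E\,\Bigl\|f-\frac1{r_j}\sum_l\varphi_l\Bigr\|_{U_{j+1}}\le\frac2{r_j}\,\E\,\Bigl\|\sum_l\varepsilon_l\varphi_l\Bigr\|_{U_{j+1}}\le2\theta\,8^{-j}.
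\]
Hence $\conv\Gamma_j\subset S_j+2\theta\,8^{-j}U_{j+1}$, where $S_j$ is the set of arithmetic means of $r_j$-tuples from $\Gamma_j$. This gives
\[
W\subset S_0+2\theta\,U_1,\qquad U_j\subset4^jS_j+(1+2\theta\,2^{-j})\,U_{j+1},\quad1\le j<J.
\]
Since $\prod_{j\ge1}(1+2\theta\,2^{-j})\le e^{2\theta}\le2$, successive substitution shows that
\begin{equation}\label{cover}
\mathcal N\bigl(W,4\theta\,(W+\mathcal E)\bigr)\le\prod_{j=0}^{J-1}\card S_j.
\end{equation}

By \eqref{card} and the inequality $r_j\ge4^j$,
\[
\sum_{j=1}^{J-1}\ln\card S_j\le\sum_{j\ge1}\frac{2an}{r_j}\le an.
\]
Next, $r\le M\le n\le N$, so counting multisets gives $\card S_0\le\binom{2N+r-1}{r}\le(3eN/r)^r$. The function $t\mapsto t\ln(3eN/t)$ increases on $(0,3N]$. Writing $\Lambda:=\ln(eN/n)\ge1$, we get
\[
\ln\card S_0\le M\ln\frac{3eN}{M}=\frac n\Lambda\bigl(\Lambda+\ln(3\Lambda)\bigr)\le3n.
\]
Moreover, $\mathcal N(W+\mathcal E,2W)\le e^{an}$ by \eqref{reg}. So \eqref{cover} implies
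\[
\vol W\le e^{(2a+3)n}\cdot(8\theta)^n\cdot\vol W.
\]
Taking $n$-th roots we arrive at $1\le8\theta e^{2a+3}=\frac12$. This contradiction proves the claim.\smallskip

{\em Step 3: construction of the vectors.} Fix $j$ and $f_1,\dots,f_R$ as in \eqref{big}, where $R=r_j$. By duality, for each $\varepsilon\in\{-1,1\}^R$ there is $\Phi(\varepsilon)\in X$ such that
\[
\max_{g\in U_{j+1}}|g(\Phi(\varepsilon))|\le1\qquad\text{and}\qquad\sum_l\varepsilon_lf_l(\Phi(\varepsilon))=\Bigl\|\sum_l\varepsilon_lf_l\Bigr\|_{U_{j+1}}.
\]
The body $U_{j+1}$ contains $W$, $\mathcal E$ and the sets $4^i\Gamma_i$ with $j<i\le J$. Therefore
\begin{equation}\label{phi}
\|\Phi(\varepsilon)\|\le1,\qquad|\Phi(\varepsilon)|\le1,\qquad|g(\Phi(\varepsilon))|\le4^{-i}\quad(g\in\Gamma_i,\ j<i\le J).
\end{equation}
Put $x_l:=\E\,\varepsilon_l\Phi(\varepsilon)$. Then $\|x_l\|\le1$, and $\sum_l\|x_l\|\ge\sum_lf_l(x_l)>\theta\,8^{-j}R$ by \eqref{big}. The second part of \eqref{ab} follows from Bessel's inequality for $f\circ\Phi$.\smallskip

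{\em Step 4: proof of \eqref{cc}.} For $f\in W$ put $g_j(f):=f$. For $j<i\le J$ use \eqref{net} to choose $g_i(f)\in\Gamma_i$ with $f-g_i(f)\in2r_i^2\mathcal E$. Then $g_J(f)=0$ and
\[
g_i(f)-g_{i+1}(f)\in4r_{i+1}^2\mathcal E=4r_i^4\mathcal E,\qquad j\le i<J.
\]
For $0\le k<J-j$ define a seminorm on $X$ by
\[
p_k(x):=\sup_{f\in W}\bigl|\bigl(g_{j+k}(f)-g_{j+k+1}(f)\bigr)(x)\bigr|.
\]
Telescoping, the identity $r_{j+k}=R^{2^k}$, and \eqref{phi} give, respectively,
\[
\|x\|\le\sum_kp_k(x),\qquad p_k(x)\le4R^{4\cdot2^k}|x|,\qquad p_k(\Phi(\varepsilon))\le2\cdot4^{-k}.
\]
Apply Lemma \ref{le1} to $p_k$ with $s:=2^kL$. Since $\rho^{L/2}\le(2R)^{-4}$, we have
\[
4R^{4\cdot2^k}\rho^{\frac s2}\le4\cdot16^{-2^k}\le4^{-k}.
\]
Consequently,
\[
\E\,\Bigl\|\sum_l\delta_l\varepsilon_lx_l\Bigr\|\le\sum_{k\ge0}2^kL\cdot3\cdot4^{-k}=6L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{te1}]
Let $X$ be the given subspace and $W$ the closed unit ball of $X^*$. For $y_1,\dots,y_u\in X$ put
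\[
w(y_1,\dots,y_u):=\max_{f\in W}\sum_l|f(y_l)|=\max_{\pm}\Bigl\|\sum_l\pm y_l\Bigr\|.
\]
Let $\beta(u)$ be the infimum of $w$ over all $u$-tuples of vectors of norm at least $1$. Normalizing such vectors does not increase $w$, so the infimum is attained at a tuple of unit vectors. The blocking argument of James \cite{J} gives
\begin{equation}\label{james}
\beta(u)^2\le\beta(u^2).
\end{equation}
Indeed, split $u^2$ unit vectors into $u$ groups of size $u$. Each group has a signed sum of norm at least $\beta(u)$, and some signed sum of these $u$ sums has norm at least $\beta(u)^2$.

Put $T:=\lceil32/\theta\rceil$ and $B:=3200/\theta$. We prove the theorem with $c:=1/(16BT)$ and $C:=2B$. If $\sqrt M<T$, any one-dimensional subspace will do. Otherwise let $u:=\lfloor\sqrt M/T\rfloor\ge\sqrt M/(2T)$. We show first that
\begin{equation}\label{beta}
\beta(u)\le B.
\end{equation}

Apply Lemma \ref{le2} with $r:=(uT)^2$, and take $\rho:=R^{-1/2}\le\frac14$. Then $L\le32$, and $\rho\sum_l|f(x_l)|\le1$ for $f\in W$ by \eqref{ab} and the Cauchy-Schwarz inequality. We now select at random, as in Talagrand's proof \cite{T} of a theorem of Alon and Milman. The contraction principle \cite[Th.~4.12]{LT} states, in particular, that $\E\sup_{t\in A}|\sum_l\varepsilon_l|t_l||\le2\,\E\sup_{t\in A}|\sum_l\varepsilon_lt_l|$ for bounded $A\subset\mathbb R^R$. Together with symmetrization and \eqref{cc} it yields
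\begin{align*}
\E\,w(\delta_1x_1,\dots,\delta_Rx_R)&\le1+\E\max_{f\in W}\Bigl|\sum_l(\delta_l-\rho)|f(x_l)|\Bigr|\\
&\le1+2\,\E\max_{f\in W}\Bigl|\sum_l\varepsilon_l\delta_l|f(x_l)|\Bigr|\\
&\le1+4\,\E\,\Bigl\|\sum_l\delta_l\varepsilon_lx_l\Bigr\|<800.
\end{align*}
Thus $w(\delta_1x_1,\dots,\delta_Rx_R)\le1600$ with probability at least $\frac12$.

Let $\eta:=\frac12\theta\,8^{-j}$. Since $\|x_l\|\le1$, it follows from \eqref{ab} that $\|x_l\|\ge\eta$ for at least $\eta R$ indices $l$. The number of such indices with $\delta_l=1$ is binomially distributed, with mean
\[
\mu\ge\eta\sqrt R=\eta\,T^{2^j}u^{2^j}\ge\eta\,T^{j+1}u^{2^j}\ge16\,u^{2^j}.
\]
By Chebyshev's inequality this number is less than $\mu/2$ with probability at most $4/\mu\le\frac14$. So for some choice of the selectors we obtain $u^{2^j}$ vectors of norm at least $\eta$ with $w\le1600$. By \eqref{james},
\[
\beta(u)^{2^j}\le\beta\bigl(u^{2^j}\bigr)\le\frac{1600}{\eta}=B\cdot8^j\le B^{j+1}\le B^{2^j}.
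\]
Taking the root of order $2^j$ gives \eqref{beta}.

It remains to secure a lower $\ell^\infty$-estimate. Take unit vectors $y_1,\dots,y_u$ with $w(y_1,\dots,y_u)\le B$, functionals $h_l\in W$ with $h_l(y_l)=1$, and new selectors of mean $1/(4B)$. Let $I$ be the set of indices $l$ such that
\[
\delta_l=1\qquad\text{and}\qquad\sum_{i\ne l}\delta_i|h_l(y_i)|\le\frac12.
\]
The sum here is independent of $\delta_l$ and has mean at most $\frac14$, so each $l$ belongs to $I$ with probability at least $1/(8B)$. Fix a realization with $m:=\card I\ge u/(8B)\ge c\sqrt M$. For all real numbers $a_l$,
\[
\frac12\max_{l\in I}|a_l|\le\Bigl\|\sum_{l\in I}a_ly_l\Bigr\|\le B\max_{l\in I}|a_l|,
\]
where the left inequality comes from applying the functional $h_l$ for which $|a_l|$ is largest. Hence $\{y_l\}_{l\in I}$ spans a $2B$-copy of $\ell^\infty_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{te2}]
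Since $C_q(X)\ge1$, we may assume that $M^{1/q}\ge32$. Then $r:=\lfloor M\rfloor\ge M/2$ satisfies $r^{1/q}\ge16$. Apply Lemma \ref{le2} with this $r$ and with $\rho=\frac14$, so that $L\le9\log_2R$. By \eqref{ab}, H\"older's inequality and \eqref{cc},
\[
\frac{\theta\,8^{-j}}4R^{\frac1q}\le R^{\frac1q-1}\,\E\sum_l\delta_l\|x_l\|\le\E\Bigl(\sum_l\|\delta_lx_l\|^q\Bigr)^{\frac1q}\le54\,C_q(X)\log_2R.
\]
Here $\log_2R=2^j\log_2r$ and $R^{1/q}\ge r^{(j+1)/q}\ge16^jr^{1/q}$. The factors depending on $j$ cancel, and
\[
C_q(X)\ge\frac{\theta}{216}\cdot\frac{r^{\frac1q}}{\log_2r}.
\]
This implies \eqref{cot}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Clearly (i) excludes (ii). If (i) fails, then by the Maurey-Pisier theorem \cite{MP} there is $q<\infty$ with $C_q(Z)<\infty$. Let $X\subset\ell^\infty_N$ be a $\lambda$-copy of an $n$-dimensional subspace of $Z$. Then $C_q(X)\le\lambda C_q(Z)$, and Theorem \ref{te2} bounds $M(n,N)$ by a number $M_0$ depending only on $q$ and $\lambda C_q(Z)$. Hence $N\ge\frac ne\,e^{n/M_0}\ge e^{n/M_0}$ for $n\ge3$, while $N\ge2$ for $n=2$. So (ii) holds with $\gamma:=\min\{1/M_0,\frac12\ln2\}$.
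\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
We recall the embedding from the proof of \cite[Th.~1.1]{Br}. Put $N:=n_{dp}$, fix a basis $g_1,\dots,g_N$ of $F_{dp}$, and choose $z_1,\dots,z_N\in K$ maximizing $|\det(g_i(z_l))|$. By Cramer's rule, $\|g\|_K\le N\max_l|g(z_l)|$ for all $g\in F_{dp}$. For $g=f^p$ with $f\in F_d$ this becomes $\|f\|_K\le N^{1/p}\max_l|f(z_l)|$. So every subspace of $F_d$ has an $N^{1/p}$-copy in $\ell^\infty_N$, and we apply Theorem \ref{te1} to that copy.
\end{proof}

\end{document}
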